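\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\E}{\mathcal{E}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\inte}{\operatorname{int}}

\begin{document}
\title[Cohn-Vossen and Huber theorems in dimension three]{The theorems of Cohn-Vossen and Huber in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study complete three-dimensional manifolds under the single assumption that the negative part $S_-$ of the scalar curvature lies in $L^{3/2}$. It is shown that such a manifold can be cut along a locally finite family of spheres and tori into Seifert pieces and finitely many hyperbolic pieces, and that $\int S_-^{3/2}$ is at least $6^{3/2}$ times the volume of the hyperbolic pieces. The bound is optimal on every three-manifold. When it is positive, it is attained only by metrics of constant curvature. For manifolds with finitely many ends and finite first Betti number, a sharp decay estimate for the conformal capacity is also obtained. In particular, these manifolds are conformally parabolic.
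\end{abstract}

\maketitle

\section{Introduction}

Let $S$ denote the scalar curvature and $S_-=\max(-S,0)$. By the theorems of Cohn-Vossen \cite{CV} and Huber \cite{Hu}, a complete noncompact surface with $\int S_-<\infty$ has finite topological type, is parabolic, and satisfies $\int S_-\geq -4\pi\chi$. Our aim is to answer the corresponding question in dimension three.

\begin{question}
Let $(M^3,g)$ be a complete manifold for which the scale invariant quantity
\[
\E(M,g)=\int_M S_-^{3/2}
\]
is finite. What are the possible topological and conformal types of $M$, and what is the best lower bound for $\E(M,g)$ in terms of the topology?
\end{question}

Higher dimensional versions of these theorems have mostly been sought under a Ricci curvature bound. For $\Ric\geq0$, Yau \cite{Y2} asked whether $R^{2-n}\int_{B_p(R)}S$ stays bounded, and Gromov \cite{G2} asked whether $S\geq1$ forces volume growth of order at most $R^{n-2}$. Munteanu and Wang \cite{MW1} answered Gromov's question for $n=3$, and it is now settled in all dimensions \cite{Ant,Ge,KZ}. Yau's bound, however, fails already for $n=3$ \cite{HZ,X}. The results below require no assumption on the Ricci curvature, the volume growth or the injectivity radius.

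All manifolds in this paper are orientable, and $M$ is connected and without boundary. A \emph{decomposition} of a three-manifold is a locally finite family of disjoint spheres and tori in its interior which cuts it into compact pieces of the following kind: once its boundary spheres are capped with balls, each piece is either Seifert fibered or \emph{hyperbolic}, meaning that its interior has a complete metric of curvature $-1$ and finite volume. The \emph{volume} of a decomposition is the total volume of its hyperbolic pieces. We let $\V(M)$ be the infimum of these volumes, with $\V(M)=\infty$ if there is no decomposition. Since hyperbolic volumes are bounded away from zero, $\V(M)$ is finite exactly when some decomposition has finitely many hyperbolic pieces. A surface is called \emph{incompressible} if it is $\pi_1$-injective.

The main result is the following.

\begin{theorem}\label{A1}
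Every complete three-dimensional manifold $(M,g)$ satisfies
\begin{equation}\label{main}
\int_M S_-^{3/2}\geq 6^{3/2}\,\V(M).
\end{equation}
\begin{itemize}
\item If the left side is finite, then $M$ has a decomposition of volume $\V(M)$ with finitely many hyperbolic pieces, whose boundary tori are incompressible in $M$.
\item For every $M$, the right side is the infimum of the left side over all complete metrics.
\item If $0<\V(M)<\infty$, then equality holds if and only if $g$ has constant negative sectional curvature and finite volume.
\end{itemize}
\end{theorem}

Thus $M$ carries a complete metric with $\E<\infty$ if and only if $\V(M)<\infty$. For closed manifolds, (\ref{main}) is a consequence of Perelman's work \cite{P}; see \cite{An} and \cite[Section 93]{KL}. We use that case in the proof. Open three-manifolds have no geometric decomposition in general, nor even a prime decomposition (see \cite{Ma}), so the existence of a decomposition is a large part of the assertion.

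Let $\|M\|$ be the simplicial volume defined by locally finite cycles \cite{G1}, and $v_3$ the volume of the regular ideal tetrahedron.

\begin{corollary}\label{A2}
Let $(M^3,g)$ be complete.
\begin{itemize}
\item If $S\geq-6$ and the volume is finite, then $\mathrm{Vol}(M,g)\geq\V(M)$, with equality if and only if $g$ is hyperbolic.
\item One has $\int_MS_-^{3/2}\geq 6^{3/2}v_3\|M\|$.
\item Suppose $\E(M,g)<\infty$. If $M$ is contractible, then it is diffeomorphic to $\R^3$. If $M$ is the interior of a compact manifold, then each boundary component is a sphere or a torus.
\end{itemize}
\end{corollary}

On cusped hyperbolic manifolds, the volume comparison was studied by Jiang and Vargas Pallete \cite{JV}, with rigidity under additional assumptions on the metric. For closed manifolds of any dimension, a bound for the simplicial volume by a multiple of $\int S_-^{n/2}$ was proposed by Gromov \cite{G2} and is the subject of the preprint \cite{OA}. When $S\geq0$, the last item concerns questions of J.~Wang \cite{W} on contractible manifolds and of Gromov \cite{G3} on handlebodies. These were answered under bounded geometry by Chodosh, Lai and Xu \cite{CLX}; see also \cite{Lo,YZ} and the subsequent work of You and Zhang \cite{YoZ}. Bargagnati and Frigerio \cite{BF} characterized $\R^3$ in the same way assuming finite volume and a lower Ricci bound.

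We turn to the conformal type. For a compact set $K$, let $\mathrm{Cap}(K,R)$ be the infimum of $\int_M|\nabla f|^3$ over compactly supported Lipschitz functions that equal $1$ on $K$ and vanish on the unbounded components of $M\setminus B_p(R)$.

\begin{theorem}\label{A3}
Let $(M^3,g)$ be a complete noncompact manifold with $k<\infty$ ends, finite first Betti number and $\E(M,g)<\infty$. Then for every compact set $K$,
\[
\limsup_{R\to\infty}\,(\ln R)^2\,\mathrm{Cap}(K,R)\leq 4\pi k.
\]
In particular, $M$ is conformally parabolic, that is, $\mathrm{Cap}(K,R)\to0$.
\end{theorem}

Equality holds on $\R^3$. Neither topological assumption can be dropped, as one sees from connected sums of unit spheres along a trivalent tree or along the lattice $\mathbb{Z}^4$. The product of a small round sphere $\mathbb{S}^2$ with a hyperbolic plane shows that there is no such result in dimension four. Under the same topological assumptions, Munteanu and Wang proved that $S\geq1$ implies parabolicity in the usual sense, first for asymptotically nonnegative Ricci curvature \cite{MW1} and then in general \cite{MW2}. For Huber type theorems with integral bounds on the Ricci tensor, see \cite{CH}.

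Let us describe the proofs. Theorem \ref{A3} is proved by applying the Gauss-Bonnet formula to the level sets of a solution of an elliptic equation. This method goes back to Jezierski and Kijowski \cite{JK} and Stern \cite{St}, and it underlies \cite{MW1}. Neumann conditions were treated by Bray and Stern \cite{BS}, and $p$-harmonic functions in \cite{AMMO,CCLT}. We take $p=3$, so that the curvature term $\int S_-|\nabla u|$ is controlled by $\E$ and the energy. A first order term, modeled on the one used by Hirsch, Kazaras, Khuri and Zhang \cite{HKKZ}, removes the need for any information on the outer boundary. The gradient estimate used in \cite{MW1} is replaced by a logarithmic cut-off in $|\nabla u|$. The same estimate gives the first step toward Theorem \ref{A1}.

\begin{theorem}\label{A4}
A complete three-dimensional manifold with $\E(M,g)<\infty$ is exhausted by compact domains bounded by spheres and tori.
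\end{theorem}

The other ingredient is that a conformal change by a harmonic function preserves the measure $S_-^{3/2}\,dv$. We use it to make the boundary of a large $\mu$-bubble \cite{G3} mean convex at an arbitrarily small cost in $\E$. A combination of $\mu$-bubbles and conformal changes appears earlier in \cite{LUY}. We then double the domain and apply Perelman's theorem, as in Agol, Storm and Thurston \cite{AST}. The final topological argument compresses an exhaustion in the manner of \cite{BT,BF}.

Theorem \ref{A3} is proved first, in Section \ref{s2}, since it displays the main estimate in its simplest setting. Section \ref{s3} contains the proof of Theorem \ref{A4}, and Section \ref{s4} the proofs of Theorem \ref{A1} and Corollary \ref{A2}.

A \emph{domain} is a compact smooth submanifold of codimension zero, possibly disconnected. The mean curvature $H_\partial$ of a boundary is taken with respect to the outer normal $n$ and is positive for a Euclidean ball. For $\tilde g=\psi^4g$ we have
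\begin{equation}\label{conf}
\tilde S=\psi^{-4}\Big(S-8\frac{\Delta\psi}{\psi}\Big),\qquad
\tilde H_\partial=\psi^{-2}\Big(H_\partial+4\frac{\partial_n\psi}{\psi}\Big),\qquad d\tilde v=\psi^6dv.
\end{equation}
In particular, for any domain $K$, a compactly supported conformal change makes the boundary of $M\setminus\inte K$ strictly mean convex. We call the resulting metric \emph{adapted to $K$}. It is complete and has finite $\E$ whenever $g$ does.

\section{Proof of Theorem \ref{A3}}\label{s2}

Let $N$ be a compact Riemannian three-manifold whose boundary components are divided into three sets $\partial_0,\partial_1,\partial_2$, with every component of $N$ meeting $\partial_0$. Let $\varphi\geq0$ be a smooth function such that $|\nabla\varphi|\leq\frac12\varphi^2$ and
\begin{equation}\label{a1}
H_\partial\geq\varphi\ \text{ on }\partial_0,\qquad H_\partial\geq-\varphi\ \text{ on }\partial_1,\qquad H_\partial\geq0\ \text{ on }\partial_2.
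\end{equation}
For $\delta>0$, choose a smooth function $\kappa:[0,\infty)\to[0,1]$ equal to $0$ on $[0,\delta/2]$ and to $1$ on $[\delta,\infty)$. Define $\rho$ by $s\rho'(s)=\kappa(s)\rho(s)$ and $\rho(\delta)=\delta$. Then $\rho$ is positive and nondecreasing, it is constant near $0$, and $\rho(s)\geq s$ with equality for $s\geq\delta$. Consider the problem
\begin{equation}\label{a2}
\begin{gathered}
\dv\big(\rho(|\nabla u|)\nabla u\big)+\varphi|\nabla u|^2=0\quad\text{on }N,\\
u=0\text{ on }\partial_0,\qquad u=1\text{ on }\partial_1,\qquad \partial_nu=0\text{ on }\partial_2.
\end{gathered}
\end{equation}
After division by $\rho$ the equation is uniformly elliptic. The maximum principle gives $0\leq u\leq1$, and \cite{Li} gives a $C^{1,\alpha}$ estimate up to the boundary for both types of boundary condition. The same estimates hold when $\varphi$ and the boundary values are multiplied by a parameter in $[0,1]$. By the Leray-Schauder theorem and Schauder theory, (\ref{a2}) has a solution $u\in C^\infty(N)$. We write
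\[
s=|\nabla u|,\qquad l(t)=\{u=t\},\qquad G=\nabla s+\tfrac12\varphi\nabla u.
\]

\begin{lemma}\label{L1}
The solution of (\ref{a2}) satisfies
\[
\int_{\{s\geq\delta\}}\frac{|G|^2}{s}+\frac12\int_NSs\leq2\pi\int_0^1\chi(l(t))\,dt+\delta\int_N\varphi^2 .
\]
\end{lemma}

\begin{proof}
On $\{s>0\}$ let $\nu=\nabla u/s$. Denote by $A$, $H=\dv\nu$, $S_t$ and $\nabla^T$ the second fundamental form, mean curvature, scalar curvature and gradient of the level sets. Put $x=-\partial_\nu s/s$ and $\mu=s/\rho\in[0,1]$. The identity $\Delta u=\partial_\nu s+sH$ and the equation give
\begin{equation}\label{a3}
\frac{\Delta u}{s}=H-x=\kappa x-\mu\varphi .
\end{equation}
Consider the vector field $Z=\nabla s-(\Delta u)\nu-\varphi\nabla u$. Since $|\nabla^2u|^2-|\nabla s|^2=s^2|A|^2+|\nabla^Ts|^2$, the Bochner formula yields
\begin{equation}\label{a4}
\dv Z=s|A|^2+\frac{|\nabla^Ts|^2}{s}+s\,\Ric(\nu,\nu)-(H+\varphi)\Delta u-s\,\partial_\nu\varphi .
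\end{equation}
By the Gauss equation $2\Ric(\nu,\nu)=S-S_t+H^2-|A|^2$ and the inequality $|A|^2\geq\frac12H^2$,
\[
\dv Z\geq\frac s2(S-S_t)+\frac{|\nabla^Ts|^2}{s}+s\Big(Q-\frac12\varphi^2\Big),
\]
where $Q=\frac34H^2-(H+\varphi)(H-x)$. Using (\ref{a3}), we find
\[
Q=\frac{(1+\kappa)(3-\kappa)}{4}x^2-\Big(\kappa+\frac{\mu(1-\kappa)}2\Big)x\varphi+\Big(\mu-\frac{\mu^2}4\Big)\varphi^2 .
\]
Thus $Q\geq\frac34x^2-|x|\varphi\geq-\frac13\varphi^2$ everywhere. Where $s\geq\delta$ we have $\kappa=\mu=1$ and $Q=(x-\frac12\varphi)^2+\frac12\varphi^2$. Hence
\begin{equation}\label{a5}
\dv Z\geq\frac s2(S-S_t)+\frac{|G|^2}{s}\mathbf 1_{\{s\geq\delta\}}-s\varphi^2\mathbf 1_{\{s<\delta\}} .
\end{equation}

We next examine the boundary, at points where $s>0$. On $\partial_0$ we have $\nu=-n$ and $\langle Z,n\rangle=-s(H_\partial-\varphi)\leq0$. On $\partial_1$ we have $\nu=n$ and $\langle Z,n\rangle=-s(H_\partial+\varphi)\leq0$. The level sets meet $\partial_2$ orthogonally. Let $k_g$ be the geodesic curvature of their boundaries and $\mathrm{II}$ the second fundamental form of $\partial_2$. Differentiating $\langle\nabla u,n\rangle=0$ along $\nu$ gives
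\[
\langle Z,n\rangle=\partial_ns=-s\,\mathrm{II}(\nu,\nu)=s(k_g-H_\partial)\leq sk_g\quad\text{on }\partial_2 .
\]

It remains to deal with critical points. In this paragraph $C$ may depend on $u$. On $\{0<s\leq\delta/2\}$ we have $|\Delta u|\leq Cs$. So (\ref{a4}) gives $\dv Z\geq-Cs$ there, and
\[
\langle\nabla s,Z\rangle=|\nabla s|^2-(\Delta u+\varphi s)\,\partial_\nu s\geq-Cs^2 .
\]
By compactness, $\dv Z\geq-Cs$ on $\{s\geq\delta/2\}$ as well. Let $\lambda$ be a smooth nondecreasing function with $\lambda=0$ on $[0,1]$ and $\lambda=1$ on $[2,\infty)$. For small $\tau$, the divergence theorem for $\lambda(s/\tau)Z$ gives
\[
\int_N\lambda(s/\tau)\dv Z\leq\int_{\partial_2}\lambda(s/\tau)\,sk_g+C\tau .
\]
As $k_g$ is bounded, Fatou's lemma shows that $\dv Z$ is integrable on $\{s>0\}$, with integral at most $\int_{\partial_2}sk_g$. By the co-area formula,
\[
\int_0^1\Big(\int_{l(t)}\frac{\dv Z}{s}-\int_{\partial l(t)}k_g\Big)dt\leq0 .
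\]
Almost every $t$ is a regular value, and then $\frac12\int_{l(t)}S_t+\int_{\partial l(t)}k_g=2\pi\chi(l(t))$. Inserting (\ref{a5}) proves the lemma.
\end{proof}

The next lemma shows that the energy is small when $\partial_1$ is far from $\partial_0$.

\begin{lemma}\label{L2}
Let $m\geq0$ and $\Lambda>0$. Suppose that $\mathrm{Area}(\partial_0)\leq\Lambda$ and $\E(N)\leq\Lambda$, and that there is a Lipschitz function $\eta:N\to[0,1]$ with
\[
\eta=1\text{ on }\partial_0,\qquad\eta=0\text{ on }\partial_1,\qquad|\nabla\eta|+\varphi\eta\leq\frac\Lambda L .
\]
Let $\delta\,(1+\int_N\varphi^2)\leq1/L$, and assume that $\chi(l(t))\leq m$ for almost every $t$. Then
\[
\int_N|\nabla u|^3\leq\frac{2\pi m+o(1)}{(\ln L)^2},
\]
where $o(1)$ depends only on $m,\Lambda,L$ and tends to zero as $L\to\infty$.
\end{lemma}

\begin{proof}
Here $C$ depends only on $m$ and $\Lambda$, and $L$ is large. Let $\Phi=\int_{\partial_0}\rho s$. Multiplying the equation by $1-u$ and integrating, we get
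\[
\Phi=\int_N\rho s^2+\int_N(1-u)\varphi s^2\geq\int_Ns^3 .
\]
Lemma \ref{L1} and H\"older's inequality then imply
\begin{equation}\label{a6}
I:=\int_{\{s\geq\delta\}}\frac{|G|^2}{s}\leq2\pi m+C\Phi^{1/3}+\frac1L .
\end{equation}
Set $a=L^{-1}\ln L$ and $b=(\ln L)^{-2}$, so that $\delta\leq a<b$. Let $\xi(s)$ be $0$ for $s\leq a$, $1$ for $s\geq b$, and $\ln(s/a)/\ln(b/a)$ in between. We apply the divergence theorem to $\eta\,\xi(s)\rho\nabla u$. Since $\rho=s$ on the support of $\xi$ and $|\nabla s|\leq|G|+\frac12\varphi s$,
\begin{align*}
\int_{\partial_0}\xi\rho s&\leq\int_{\{s\geq a\}}(|\nabla\eta|+\varphi\eta)s^2+\frac1{\ln(b/a)}\int_{\{s\geq a\}}\eta s|\nabla s|\\
&\leq\frac{C\Phi}{La}+\frac{\Phi^{1/2}I^{1/2}}{\ln(b/a)} .
\end{align*}
Also $\int_{\partial_0}(1-\xi)\rho s\leq\Lambda b^2$. Since $\ln(b/a)=(1-o(1))\ln L$, it follows that
\begin{equation}\label{a7}
\Phi\leq\frac{C}{(\ln L)^4}+\frac{C\Phi}{\ln L}+(1+o(1))\frac{\Phi^{1/2}I^{1/2}}{\ln L}.
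\end{equation}
Together, (\ref{a6}) and (\ref{a7}) force $\Phi=o(1)$, and therefore $I\leq2\pi m+o(1)$. For $y=\Phi^{1/2}\ln L$, inequality (\ref{a7}) now reads $(1-o(1))y^2\leq o(1)+y\,(2\pi m+o(1))^{1/2}$. Thus $y^2\leq2\pi m+o(1)$.
\end{proof}

We can now prove Theorem \ref{A3}, which we recall.

\begin{theorem}
If $(M^3,g)$ is complete and noncompact, with $k<\infty$ ends, finite first Betti number and $\E(M,g)<\infty$, then $\limsup_{R\to\infty}(\ln R)^2\mathrm{Cap}(K,R)\leq4\pi k$ for every compact set $K$.
\end{theorem}

\begin{proof}
By enlarging $K$, we may assume that it is a connected domain and that $H_1(K;\R)\to H_1(M;\R)$ is onto. For large $R$, take a connected domain between $B_p(R-1)$ and $B_p(R)$, and let $D$ be its union with the bounded components of its complement. Then $D$ is disjoint from the unbounded components of $M\setminus B_p(R)$.

We work with a metric adapted to $K$. This does not affect the conformally invariant integral $\int|\nabla f|^3$, and $\mathrm{dist}(K,\partial D)\geq R-C$ with $C$ independent of $R$. Put $N=D\setminus\inte K$, $\partial_0=\partial K$ and $\partial_1=\partial D$. Choose a smooth function $d\geq0$ on $D$ which vanishes on $\partial D$, has $|\nabla d|\leq2$, and differs from $\mathrm{dist}(\cdot,\partial D)$ by at most $1$. Let
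\[
\varphi=\frac4{d+\sigma},\qquad\eta=\max\Big(0,1-\frac2R\,\mathrm{dist}(\cdot,K)\Big),
\]
where $\sigma>0$ is so small that $H_\partial\geq-\varphi$ on $\partial D$. Then $|\nabla\varphi|\leq\frac12\varphi^2$, and $\varphi\leq C/R$ on the support of $\eta$. In particular, (\ref{a1}) holds for large $R$. Solve (\ref{a2}) with $\delta$ as in Lemma \ref{L2} for $L=R$, and extend $u$ by $0$ on $K$ and by $1$ outside $D$.

We count the components of a regular level set $l(t)$ as in \cite{MW1}. By the maximum principle, $\{u<t\}$ is connected and all components of $\{u>t\}$ are unbounded. So there are at most $k$ of the latter. If two components of $l(t)$ bordered the same one, some loop would cross a component of $l(t)$ exactly once. This is impossible, because $K$ carries $H_1(M;\R)$ and is disjoint from $l(t)$. Hence $\chi(l(t))\leq2k$. The result follows from Lemma \ref{L2} by using $f=1-u$ in the definition of the capacity.
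\end{proof}

\section{Proof of Theorem \ref{A4}}\label{s3}

Without topological assumptions, the level sets may contain many spheres. We will exclude them by cutting along minimal spheres, and this requires a mean convex barrier. The following lemma provides one.

\begin{lemma}\label{L3}
Let $(M^3,g)$ be complete and noncompact, $B_0\subset M$ compact, and $\varepsilon>0$. There exist a connected domain $\Omega$ containing $B_0$ in its interior and a smooth positive function $\psi$ on $\Omega$, equal to $1$ on $B_0$, such that $(\Omega,\psi^4g)$ has strictly mean convex boundary and
\[
\E(\Omega,\psi^4g)\leq\E(M,g)+\varepsilon .
\]
\end{lemma}

\begin{proof}
We may assume that $B_0$ is a connected domain. Let $B$ be its union with a thin collar and $d$ the distance to $B$. On $M\setminus\inte B$ define
\[
Y=\tfrac1{10}e^{-cd}\,\theta(d)\nabla d,\qquad h_0=-\dv Y .
\]
Here $\theta$ is a nonincreasing cut-off function, equal to $1$ near $0$ and supported where $d$ is smooth. Fix $c$ so large that $h_0\geq0$ everywhere and $h_0>H_{\partial B}+1$ on $\partial B$.

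Let $r\geq0$ be a smooth proper function on $M$ with $|\nabla r|\leq1$. For a large regular value $L$, set
\[
D=\{r\leq L\},\qquad\varphi=\frac{10}{L+\sigma-r},\qquad h=h_0-\varphi,
\]
with $\sigma>0$ so small that $h<H_{\partial D}$ on $\partial D$. Note that $|\nabla\varphi|\leq\varphi^2/10$, and that $\varphi\to0$ uniformly on compact sets as $L\to\infty$. In particular, $h>H_{\partial B}$ on $\partial B$. Under these two barrier conditions, the functional
\[
\mathrm{Area}(\partial\Omega)-\int_{\Omega\setminus B}h,\qquad B\subset\Omega\subset D,
\]
has a smooth minimizer $\Omega$ whose boundary avoids $\partial B\cup\partial D$ and has mean curvature $h$; see \cite[Section 5]{G3} or \cite{R}.

The minimizing property implies a trace inequality. Let $\Omega'=\Omega\setminus\inte B$ and let $\zeta\geq0$ be smooth on $\Omega'$. Comparing $\Omega$ with $B\cup\{\zeta<t\}$ gives, for almost every $t>0$,
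\[
\mathrm{Area}(\partial\Omega\cap\{\zeta>t\})-\int_{\{\zeta>t\}}h\leq\mathrm{Area}\{\zeta=t\}+\mathrm{Area}(\partial B\cap\{\zeta>t\}).
\]
Integration in $t$ yields
\[
\int_{\partial\Omega}\zeta+\int_{\Omega'}\varphi\zeta\leq\int_{\Omega'}|\nabla\zeta|+\int_{\partial B}\zeta+\int_{\Omega'}h_0\zeta .
\]
Since $|Y|\leq\frac1{10}$, the last term is at most $\frac1{10}\big(\int_{\Omega'}|\nabla\zeta|+\int_{\partial\Omega}\zeta+\int_{\partial B}\zeta\big)$. Therefore,
\[
9\int_{\partial\Omega}\zeta+10\int_{\Omega'}\varphi\zeta\leq11\int_{\Omega'}|\nabla\zeta|+11\int_{\partial B}\zeta .
\]
This remains true if $\Omega$ is replaced by its component containing $B$, which we now do. For $\zeta=\varphi f^2$ we have
\[
11|\nabla\zeta|\leq\tfrac{11}{10}\varphi^2f^2+22\varphi|f||\nabla f|\leq10\varphi^2f^2+14|\nabla f|^2,
\]
and so
\begin{equation}\label{b1}
9\int_{\partial\Omega}\varphi f^2\leq14\int_{\Omega'}|\nabla f|^2+11\int_{\partial B}\varphi f^2 .
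\end{equation}
Taking $f=1$ shows that $\int_{\partial\Omega}\varphi\to0$ as $L\to\infty$. If $f\in H^1(\Omega\setminus B_0)$ vanishes on $\partial B_0$, then $\int_{\partial B}f^2\leq C\int_{B\setminus B_0}|\nabla f|^2$ with $C$ independent of $L$. For such $f$ and large $L$, (\ref{b1}) gives
\begin{equation}\label{b2}
\int_{\partial\Omega}\varphi f^2\leq2\int_{\Omega\setminus B_0}|\nabla f|^2 .
\end{equation}

By (\ref{b2}), the form $3\int|\nabla f|^2-\int_{\partial\Omega}\varphi f^2$ is coercive on these functions. Hence there is a smooth solution of
\[
\Delta f=0\text{ on }\Omega\setminus B_0,\qquad f=0\text{ on }\partial B_0,\qquad3\,\partial_nf=\varphi(1+f)\text{ on }\partial\Omega .
\]
Testing with the negative part of $f$ shows that $f\geq0$. Testing with $f$ and using (\ref{b2}) twice, we get
\[
\int|\nabla f|^2\leq\int_{\partial\Omega}\varphi f\leq\Big(\int_{\partial\Omega}\varphi\Big)^{1/2}\Big(2\int|\nabla f|^2\Big)^{1/2}.
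\]
Thus $\int|\nabla f|^2\to0$. Being harmonic, $f$ tends to zero smoothly on compact subsets of $\inte B\setminus B_0$ as $L\to\infty$.

Fix a cut-off function $\beta$ which is $0$ near $B_0$ and $1$ near $M\setminus\inte B$, and put $\psi=1+\beta f$. Then $\Delta\psi$ is supported in a fixed compact set and tends to zero uniformly. By (\ref{conf}),
\[
\E(\Omega,\psi^4g)=\int_\Omega\Big(S-8\frac{\Delta\psi}\psi\Big)_-^{3/2}\leq\E(M,g)+\varepsilon
\]
for large $L$. The new mean curvature of $\partial\Omega$ is $\psi^{-2}(h_0-\varphi+\frac43\varphi)>0$.
\end{proof}

Call a compact three-manifold \emph{punctured irreducible} if capping its boundary spheres with balls makes it irreducible. We need the following standard consequence of the work of Meeks, Simon and Yau.

\begin{lemma}\label{L4}
Let $X$ be a compact three-manifold with strictly mean convex boundary. There is a finite, possibly empty, disjoint union $\Gamma\subset\inte X$ of embedded minimal spheres and projective planes such that the metric completion of each component of $X\setminus\Gamma$ is punctured irreducible.
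\end{lemma}

\begin{proof}
By Kneser's theorem, a finite system of spheres cuts $X$ into punctured irreducible manifolds. Minimize its area under isotopy, and let $\Gamma$ be the support of the limit. By \cite[Theorem 1, Remark 3.27 and Section 6]{MSY}, $\Gamma$ consists of disjoint minimal spheres and projective planes. Moreover, after disk surgeries and the removal of spheres that bound balls, the system becomes isotopic to a union of parallel copies of the spheres of $\Gamma$ and of the boundaries of tubular neighborhoods of its projective planes. Both operations keep the complementary components punctured irreducible.
\end{proof}

A compact three-manifold, possibly empty or disconnected, will be called \emph{toral} if its boundary consists of spheres and tori. Theorem \ref{A4} then takes the following form.

\begin{theorem}\label{T3}
If $(M^3,g)$ is complete and $\E(M,g)<\infty$, then every compact set $K$ lies in the interior of a toral domain.
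\end{theorem}

\begin{proof}
We may assume that $M$ is noncompact and that $K$ is a connected domain. After attaching small handles, all components of $\partial K$ have positive genus. Replace $g$ by a metric adapted to $K$. For large $L$, apply Lemma \ref{L3} with $\varepsilon=1$ and $B_0=\{\mathrm{dist}(\cdot,K)\leq L\}$. Then apply Lemma \ref{L4} to $X=\Omega\setminus\inte K$ with the metric $\psi^4g$.

Let $N$ be the disjoint union of the completions of those components of $X\setminus\Gamma$ that meet $\partial K$. Let $\partial_0=\partial K$, let $\partial_1$ consist of the other boundary components of positive genus, and let $\partial_2$ consist of the boundary spheres. Note that $\partial_1\subset\partial\Omega$, and that (\ref{a1}) holds with $\varphi=0$. Let $u$ solve (\ref{a2}) with $\varphi=0$ and $\delta=1/L$.

We claim that each component $F$ of a regular level set $l(t)$, $0<t<1$, has positive genus. Otherwise, cap $\partial_2$ with balls, and cap $\partial F$ with disjoint disks inside these balls. The resulting sphere bounds a ball. The part of this ball lying in $N$ is bounded by $F$ and portions of $\partial_2$. The divergence theorem then gives $\int_F\rho s=0$, a contradiction. Consequently $\chi(F)\leq0$, with equality only if $F$ is a closed torus.

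Both $\mathrm{Area}(\partial_0)$ and $\E(N)$ are bounded independently of $L$. Lemma \ref{L2}, with $m=0$ and $\eta=\max(0,1-\mathrm{dist}_g(\cdot,K)/L)$, shows that $\int_Ns^3\to0$ as $L\to\infty$. By Lemma \ref{L1},
\[
2\pi\int_0^1\chi(l(t))\,dt\geq-\frac12\E(N)^{2/3}\Big(\int_Ns^3\Big)^{1/3}>-2\pi
\]
for large $L$. So $\chi(l(t))=0$ for some regular value $t\in(0,1)$, and this level set is a possibly empty union of closed tori. The boundary of $\{u\leq t\}$ therefore consists of $\partial K$, these tori, and some entire spheres of $\partial_2$. Remove thin open collars of those spheres and add $K$. The result is the required domain in $M$.
\end{proof}

\section{Proof of Theorem \ref{A1}}\label{s4}

We begin with the known properties of $\V$ on toral manifolds $W$.

\begin{itemize}
\item[(V1)] The infimum $\V(W)$ is attained and equals $v_3\|W,\partial W\|$. It is unchanged by capping boundary spheres, and for a hyperbolic piece it equals the volume. Cutting a closed manifold along spheres and incompressible tori does not change $\V$. These facts follow from geometrization \cite{P} and the results of Gromov, Thurston and Soma on simplicial volume \cite{G1,T,So}; see also \cite{BB}.
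\item[(V2)] The values $\V(W)$ form a well-ordered set, by the J{\o}rgensen-Thurston theorem \cite[Chapter 6]{T}. We denote the least positive value by $v_0$.
\item[(V3)] Gluing a solid torus to a hyperbolic piece strictly decreases $\V$. Indeed, orbifold filling of large order along the same slope gives a hyperbolic orbifold of smaller volume \cite{T,NZ}. A manifold cover of this orbifold of finite degree $q$ maps to the filled manifold with degree $q$, so (V1) applies.
\item[(V4)] If $W$ is closed, then $\E(W,g)\geq6^{3/2}\V(W)$ for every $g$. Indeed, for $W$ connected with $\V(W)>0$, the Yamabe invariant is $-6\V(W)^{2/3}$ by \cite{P,An,KL}. By H\"older's inequality, the Yamabe constant of $g$ is at least $-\E(W,g)^{2/3}$.
\end{itemize}

\begin{lemma}\label{L5}
If a decomposition of a toral manifold $W$ has volume $\V(W)$, then the boundary tori of its hyperbolic pieces are incompressible in $W$.
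\end{lemma}

\begin{proof}
We use induction on the number of tori in the decomposition. The boundary tori of a piece are incompressible in that piece unless it caps off to a solid torus. If no piece of this kind borders a torus of the decomposition, then all pieces are $\pi_1$-injective in $W$ by van Kampen's theorem, and we are done.

Otherwise, merge such a piece with its neighbor across that torus. The neighbor is not hyperbolic, for then (V3) would give a decomposition of smaller volume. A Dehn filling of a Seifert manifold is Seifert or a connected sum of Seifert manifolds \cite{He}, so the merged piece can be decomposed along spheres alone. We obtain a decomposition with the same hyperbolic pieces and fewer tori.
\end{proof}

In the next three lemmas, $(M,g)$ is complete and noncompact with $\E(M,g)<\infty$. For a toral domain $K$, possibly empty, write $M_K=M\setminus\inte K$ and define
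\[
v(K)=\sup_W\V(W),
\]
where $W$ ranges over the toral domains in $M_K$ whose boundary tori are incompressible in $M_K$.

\begin{lemma}\label{L6}
We have $6^{3/2}v(\emptyset)\leq\E(M,g)$, and $v(K)<\infty$ for every toral domain $K$.
\end{lemma}

\begin{proof}
Let $g_K$ be a metric adapted to $K$, with $g_\emptyset=g$. Take $W$ as in the definition of $v(K)$, pushed slightly off $\partial K$. Apply Lemma \ref{L3} to $g_K$ with $B_0$ a compact neighborhood of $K\cup W$. This gives a metric on $X=\Omega\setminus\inte K$ with mean convex boundary and $\E(X)\leq\E(M,g_K)+\varepsilon$.

Let $DX$ be the double of $X$. By \cite[Proposition 3.1]{Mi}, the doubled metric is a uniform limit of smooth metrics which agree with it outside shrinking neighborhoods of $\partial X$ and whose scalar curvature is uniformly bounded below. So $DX$ has a smooth metric with $\E(DX)\leq2\E(M,g_K)+3\varepsilon$.

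Since $DX$ retracts onto $X$, the boundary tori of $W$ and of its mirror image are incompressible in $DX$. By (V1), $\V(DX)\geq2\V(W)$. Applying (V4) and letting $\varepsilon\to0$, we conclude that $6^{3/2}\V(W)\leq\E(M,g_K)$.
\end{proof}

\begin{lemma}\label{L7}
Let $K$ be a toral domain, and let $P\subset M_K$ be a compact properly embedded two-sided surface whose components are incompressible in $M_K$. Then $K\cup P$ lies in the interior of a toral domain $K'$ whose boundary tori are incompressible in $M_K$.
\end{lemma}

\begin{proof}
By Theorem \ref{T3} there are toral domains containing $K\cup P$ in their interior. Let $K'$ be one with the fewest boundary tori. If the conclusion fails, the loop theorem gives an embedded disk $\Delta\subset M\setminus K$ which meets $\partial K'$ exactly in $\partial\Delta$, an essential curve on a torus.

In general position, $\Delta\cap P$ consists of circles, and each of them bounds a disk in $P$. Choose a circle that is innermost on $P$, and replace the subdisk of $\Delta$ that it bounds by a parallel copy of the disk in $P$. After finitely many such steps, $\Delta$ misses $P$. Adding a neighborhood of $\Delta$ to $K'$, or removing it from $K'$, now turns a boundary torus into a sphere. This contradicts the choice of $K'$.
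\end{proof}

Note that in Lemma \ref{L7} the components of $M_{K'}$ are $\pi_1$-injective in $M_K$.

\begin{lemma}\label{L8}
The manifold $M$ has a decomposition of volume at most $v(\emptyset)$ with finitely many hyperbolic pieces, whose boundary tori are incompressible in $M$.
\end{lemma}

\begin{proof}
Call a toral domain $K$ \emph{terminal} if $v(K)=0$ and its boundary tori are incompressible in $M_K$.

We first show that every toral domain $K$ lies in the interior of a terminal one. By Lemma \ref{L6}, there is $W\subset M\setminus K$, admissible in the definition of $v(K)$, with $\V(W)>v(K)-v_0$. Apply Lemma \ref{L7} with $P=\partial W$, and let $K'$ be the union of $W$ with the resulting domain. Adding $W$ only deletes boundary components, so $K'$ is toral and its boundary tori are incompressible in $M_K$. If $W'$ is admissible for $v(K')$, then the disjoint union $W\cup W'$ is admissible for $v(K)$. Hence $\V(W')<v_0$, that is, $\V(W')=0$. So $K'$ is terminal.

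Now let $K$ be a toral domain and $B$ a compact set. Among the terminal domains containing $K\cup B$ in their interior, choose $K'$ so that $\V(K'\setminus\inte K)$ is least. This is possible by Theorem \ref{T3}, the previous step and (V2). Fix a decomposition of $K'\setminus\inte K$ of least volume, and shrink its hyperbolic pieces slightly so that they are disjoint and lie in the interior. We claim that their boundary tori are incompressible in $M_K$. Granting this, their union is admissible for $v(K)$, and so
\begin{equation}\label{c1}
\V(K'\setminus\inte K)\leq v(K).
\end{equation}

Suppose that one of these tori, $T$, has a compressing disk $\Delta\subset M\setminus K$. Choose $\Delta$ transverse to $\partial K'$ with the fewest intersection circles, and let $P=\Delta\cap M_{K'}$. Then $P$ is incompressible in $M_{K'}$. Indeed, the boundary of a compressing disk for $P$ would bound a subdisk of $\Delta$ meeting $\partial K'$, and exchanging the two disks would reduce the number of circles.

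Apply Lemma \ref{L7} to $K'$ and $P$, obtaining a domain $K''\supset K'\cup\Delta$. We have $v(K'')\leq v(K')=0$, so $K''$ is terminal. Also $K''\setminus\inte K'$ is admissible for $v(K')$, so it has a decomposition without hyperbolic pieces. Our decomposition of $K'\setminus\inte K$ therefore extends to one of $K''\setminus\inte K$ with the same volume. By the choice of $K'$, this volume equals $\V(K''\setminus\inte K)$. Lemma \ref{L5} says that $T$ is incompressible in $K''\setminus\inte K$. But this manifold contains $\Delta$. The claim is proved.

Starting from $K_0=\emptyset$, let $K_i$ be the domain $K'$ associated with $K=K_{i-1}$ and $B=\overline{B_p(i)}$. By (\ref{c1}), $\V(K_1)\leq v(\emptyset)$ and $\V(K_{i+1}\setminus\inte K_i)=0$ for $i\geq1$. The surfaces $\partial K_i$, together with the chosen decompositions of the layers, form the required decomposition.
\end{proof}

The last lemma supplies the metrics which show that (\ref{main}) is sharp.

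\begin{lemma}\label{L9}
If $M$ has a decomposition of finite volume $V$, then for each $\varepsilon>0$ it has a complete metric with $\E\leq6^{3/2}V+\varepsilon$.
\end{lemma}

\begin{proof}
There are countably many pieces and surfaces, so it is enough to make the cost of each step arbitrarily small.

We first give each capped piece a metric which is a flat product near its boundary. On a hyperbolic piece, change each cusp $dt^2+e^{-2t}\gamma$ to $dt^2+e^{-2T}\omega(t-T)^2\gamma$ and truncate it. Here $\omega>0$ is fixed, with $\omega(t)=e^{-t}$ for $t\leq0$ and $\omega$ constant for $t\geq1$. Then $\E$ is at most $6^{3/2}$ times the hyperbolic volume plus $O(e^{-2T})$. On a Seifert piece, take a metric which is invariant under the local circle actions and is a flat product near the boundary. Shrinking the fibers keeps the curvature bounded and makes the volume tend to zero \cite{CG}, so $\E\to0$.

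Along a torus of the decomposition we may take the gluing map to be affine. Join the two flat metrics by a path $\gamma_\tau$, $0\leq\tau\leq1$, of translation invariant metrics which is constant near its ends. Insert a neck of length $\ell\geq1$ with metric $dt^2+\gamma_{t/\ell}$. On it $|S|\leq C\ell^{-2}$ and the volume is at most $C\ell$, so the cost is $O(\ell^{-2})$.

A sphere of the decomposition corresponds to two capping balls. Near the center of each, interpolate in normal coordinates so that the metric becomes flat on $\{|x|\leq r\}$. The curvature stays bounded, so this costs $O(r^3)$. Next multiply the metric by $(1+a\beta/|x|)^4$, where $\beta$ is a cut-off function supported in the flat ball and equal to $1$ near its center. By (\ref{conf}) the cost tends to zero with $a$. After removing $\{|x|<a\}$, the new boundary is the round totally geodesic horizon of a Schwarzschild metric. Use the same $a$ on both sides, and join the two horizons by a round cylinder of length one. The result is a $C^{1,1}$ warped product, which can be smoothed in arbitrarily thin collars with bounded curvature.

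The manifold obtained is diffeomorphic to $M$. It is complete, because a divergent path crosses infinitely many necks of length at least one.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A1}]
We may assume $\E(M,g)<\infty$ in proving (\ref{main}). If $M$ is closed, then (\ref{main}) is (V4), and the first item follows from (V1) and Lemma \ref{L5}. If $M$ is noncompact, Lemmas \ref{L8}, \ref{L6} and \ref{L9} give
\begin{equation}\label{c2}
6^{3/2}\V(M)\leq6^{3/2}v(\emptyset)\leq\inf_{g'}\E(M,g')\leq6^{3/2}\V(M),
\end{equation}
where $g'$ ranges over complete metrics. This proves (\ref{main}) and, with Lemma \ref{L8}, the first item. The second item follows for every $M$ from (\ref{main}) and Lemma \ref{L9}.

Suppose that $\E(M,g)=6^{3/2}\V(M)$ is positive and finite. Then $g$ minimizes $\E$ among complete metrics. Let $w=S_-^{1/2}$. The function $x\mapsto x_-^{3/2}$ is $C^1$, so we may differentiate $\E(M,g+th)$ for any compactly supported symmetric tensor $h$. We obtain
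\[
\int_M\Big(-\frac32w\big(-\Delta\operatorname{tr}h+\dv\dv h-\langle\Ric,h\rangle\big)+\frac12w^3\operatorname{tr}h\Big)=0 .
\]
Thus, in the sense of distributions,
\begin{equation}\label{c3}
\nabla^2w-(\Delta w)g=w\,\Ric+\tfrac13w^3g .
\end{equation}
Since $wS=-w^3$, the trace of (\ref{c3}) is $\Delta w=0$. So $w$ is a smooth nonnegative harmonic function with $0<\int_Mw^3<\infty$. By Yau's theorem \cite{Y1}, a harmonic function in $L^p$, $1<p<\infty$, on a complete manifold is constant. Hence $w$ is a positive constant, the volume is finite, and (\ref{c3}) becomes $\Ric=-\frac13w^2g$. In dimension three this means that $g$ has constant negative curvature.

Conversely, let $g$ have curvature $-1$ and finite volume. Then $\V(M)\geq\mathrm{Vol}(M,g)$. This follows from (V1) if $M$ is closed, and otherwise from (\ref{c2}), because a compact core is admissible for $v(\emptyset)$. As $\E(M,g)=6^{3/2}\mathrm{Vol}(M,g)$, equality holds in (\ref{main}) for $g$ and all its multiples.
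\end{proof}

\begin{proof}[Proof of Corollary \ref{A2}]
If $S\geq-6$, then $\E(M,g)\leq6^{3/2}\mathrm{Vol}(M,g)$, with equality only for $S\equiv-6$. So the first item follows from Theorem \ref{A1}.

For the second item it suffices to show that $v_3\|M\|\leq\V(M)$. Let $W_j$ be the pieces of a decomposition. Spheres and tori have amenable fundamental groups. By Gromov's equivalence theorem \cite{G1,BB}, for any $\varepsilon_j>0$ there is a relative fundamental cycle $z_j$ of $W_j$ with $|z_j|_1\leq\V(W_j)/v_3+\varepsilon_j$ and $|\partial z_j|_1\leq\varepsilon_j$. On each surface $F$ of the decomposition, the contributions from the two sides add up to a null-homologous cycle. By \cite{MM}, it bounds a chain in $F$ whose norm is at most $C_F$ times its own. Subtracting these chains from $\sum z_j$ gives a locally finite fundamental cycle of $M$. For suitably small $\varepsilon_j$, its norm exceeds $\sum\V(W_j)/v_3$ by as little as we wish.

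Finally, let $\E(M,g)<\infty$. Then $\|M\|<\infty$, and by \cite{BF} the only contractible three-manifold with finite simplicial volume is $\R^3$. If $M$ is the interior of a compact manifold with a boundary component $\Sigma$, then Theorem \ref{A4} gives a union of spheres and tori in a collar of $\Sigma$ which is homologous to $\Sigma$. One of them maps to $\Sigma$ with nonzero degree, so $\Sigma$ has genus at most one.
\end{proof}

\end{document}
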